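\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{proof}[1][]{\noindent{\bf Proof#1:} }{\hspace*{\fill}$\square$\medskip\par}

\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}\,}
\def\dd{{\rm d}}
\def\eps{\varepsilon}
\def\BB{{\mathcal B}}
\def\CC{{\mathcal C}}
\def\DD{{\mathcal D}}
\def\KK{{\mathcal K}}
\def\MM{{\mathcal M}}
\def\NN{{\mathcal N}}
\def\OO{{\mathcal O}}
\def\VV{{\mathcal V}}
\def\XX{{\mathcal X}}
\def\tod{~\stackrel{d}{\to}~}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Breaking a chain of Newtonian particles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a chain of particles that moves by Newton's equations, without noise or friction. Its first $d$ bonds have a potential of Lennard--Jones type and can break; the rest is an infinite harmonic chain of light particles. The chain starts in thermal equilibrium and is held under a constant or slowly growing force.

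In the low temperature limit we prove that the break time is exponential with the Kramers--Grote--Hynes rate, that the break force under slow pulling has a Gumbel law, and we find the law of the break position. These results follow from a general escape law for a mechanical system coupled to a harmonic heat bath with memory. The bath need not be Markovian or strongly mixing.
\end{abstract}

\tableofcontents

\section{Introduction and main results}
\subsection{Introduction}

A molecular chain under tension breaks when a thermal fluctuation carries one of its bonds over an energy barrier. In most mathematical work on this problem the fluctuations are postulated: the particles are driven by Brownian motions. For this model, Aurzada, Betz and Lifshits found the limit laws of the break time and the break position, first for harmonic bonds \cite{ABL} and then for convex ones \cite{ABL2}. Earlier, chains with a single mobile particle were treated in \cite{AB,ABH}.

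In a mechanical chain the fluctuations are produced by the motion itself, and only the initial state is random. One would like to know whether such a chain has an exponential lifetime, and at what rate. The introduction of \cite{ABL3} points to the Newtonian case with a non-quadratic potential as a difficult one. It has been studied non-rigorously, e.g.\ in \cite{OT}; see \cite{MM} for rigorous results on harmonic chains.

The same question underlies the theory of reaction rates \cite{HTB}. A mechanical system coupled to harmonic oscillators obeys a Langevin equation with memory \cite{Rub,FKM,Zwa}. Grote and Hynes \cite{GH} predicted its escape rate, extending the formula of Kramers \cite{Kra}, and Pollak \cite{Pol} identified this rate with an equilibrium flux of the Hamiltonian system. A flux, however, only bounds the probability of escape from above. A few exceptional trajectories might carry all of it while the others never escape. To obtain a law for the escape time one has to show that a deterministic system forgets its past, and to control it for exponentially long times.

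The proofs of Kramers' formula that we know of concern Markov processes. They use potential theory or the spectrum of the generator; see \cite{BEGK} for reversible diffusions and \cite{HHS,BLM,WZ} for degenerate ones. Memory is accessible to these methods when it can be removed by adding finitely many variables. For other baths, return to equilibrium was proved by Jak\v si\'c and Pillet \cite{JP}, but this gives no escape law.

In this paper we prove the escape law, with the exact prefactor, for a large class of harmonic baths and for arbitrary potentials with non-degenerate saddles (Theorem~\ref{thm:general}). The potential may vary slowly in time. To our knowledge this is the first proof of the Grote--Hynes formula that does not rely on a Markovian description. We then apply it to a Newtonian chain with any finite number of Lennard--Jones bonds, whose only source of heat is its own harmonic continuation. Under constant force the break time is exponential (Theorem~\ref{thm:constant}), and under slow pulling the break force has Gumbel fluctuations (Theorem~\ref{thm:pulling}).

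The force exerted by a harmonic chain has bounded spectrum. It is therefore an analytic function of time, and any piece of its past determines its whole future. So there is no strong mixing of the kind used in \cite{ABL}. We keep from that paper the division of time into long blocks, but the independence of the blocks has to come from the mechanics. It comes from the energy that the chain radiates to infinity.

The model and the results are given in Sections~\ref{sec:model} and~\ref{sec:results}. Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:saddle} describes the motion near a saddle and Section~\ref{sec:memory} proves the loss of memory. The theorems are proved in Section~\ref{sec:proofs}.

\subsection{The model}\label{sec:model}

Let $d\ge1$. The particles have positions $X^0=0,X^1,X^2,\ldots$ on the line, and the bond lengths are $r_i:=X^i-X^{i-1}$. The first $d$ particles have unit mass and are joined by a potential $U$. The others, which we call the {\it handle}, have mass $m$ and are joined by springs of stiffness $\nu$. A force $f(t)=f_0+\eps t$ pulls particle $d$:
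\begin{equation}\label{eqn:newton}
\begin{cases}
\ddot X^i=U'(r_{i+1})-U'(r_i), & 1\le i<d;\\
\ddot X^d=f(t)+\nu(r_{d+1}-1)-U'(r_d);\\
m\ddot X^i=\nu(r_{i+1}-r_i), & i>d.
\end{cases}
\end{equation}
For $\eps=0$ this is, after a shift of the rest lengths in the handle, an infinite chain under uniform tension $f_0$.

Fix $0<f_0\le f_1$. We assume that $U$ is smooth on a half-line $(r_0,\infty)$, where $r_0\ge-\infty$, and tends to $\infty$ at $r_0$. For each $f\in[f_0,f_1]$ the equation $U'(r)=f$ is to have exactly two solutions $r_f<\bar r_f$, with
\[
 a:=U''(r_f)>0,\qquad \bar a:=-U''(\bar r_f)>0 .
\]
The Lennard--Jones and Morse potentials qualify for all forces below $\max U'$. Put
\[
 W_f(r):=U(r)-U(r_f)-f\,(r-r_f),\qquad \Delta_f:=W_f(\bar r_f).
\]
We fix a break length $b$ beyond the barrier, such that $b>\bar r_f$ and $W_f(b)>0$ for all $f\in[f_0,f_1]$. The {\it break time} is
\[
 \tau:=\min_{1\le i\le d}\tau^i,\qquad \tau^i:=\inf\{t\ge0: r_i(t)=b\}.
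\]

The initial state is the Gibbs state of the unbroken chain at inverse temperature $\beta$. That is, all velocities and bond lengths are independent, the velocities are Maxwellian, $r_i$ has density proportional to $e^{-\beta W_{f_0}}$ on $(r_0,\bar r_{f_0})$ for $i\le d$, and $r_i$ is normal with mean $1$ and variance $(\beta\nu)^{-1}$ for $i>d$. Nothing else is random. We let $\beta\to\infty$, keeping $d,U,m,\nu$ fixed.

\subsection{Main results}\label{sec:results}

For $\lambda>0$ define recursively
\begin{align*}
 Z^-_0&:=\infty, & Z^-_j&:=\lambda^2+\big(a^{-1}+(Z^-_{j-1})^{-1}\big)^{-1},\\
 Z^+_d&:=\lambda^2+\frac{2\nu\lambda}{\lambda+\sqrt{\lambda^2+4\nu/m}}, &
 Z^+_j&:=\lambda^2+\big(a^{-1}+(Z^+_{j+1})^{-1}\big)^{-1}.
\end{align*}
Let $\lambda_i=\lambda_i(f)$ be the unique positive solution of
\begin{equation}\label{eqn:lambdachain}
 \frac1{Z^-_{i-1}}+\frac1{Z^+_i}=\frac1{\bar a}.
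\end{equation}
It is the growth rate of the unstable mode of the infinite chain when bond $i$ sits on top of its barrier. Set
\begin{equation}\label{eqn:ratechain}
 \Gamma_i(f):=\frac{\lambda_i}{2\pi}\sqrt{\frac a{\bar a}}\;e^{-\beta\Delta_f},\qquad
 \Gamma:=\sum_{i=1}^d\Gamma_i,\qquad p_i(f):=\frac{\lambda_i}{\lambda_1+\dots+\lambda_d}.
\end{equation}

\paragraph{Constant force.}

\begin{thm}\label{thm:constant}
There is $m_0>0$, depending only on $d,U,b,f_0,f_1$, such that the following holds if $m\le m_0\min(1,\nu)$. Let $\eps=0$. Then, as $\beta\to\infty$,
\[
 \P\big(\Gamma(f_0)\,\tau\le x,\ \tau=\tau^i\big)\to p_i(f_0)\,(1-e^{-x}),\qquad x\ge0,\quad 1\le i\le d .
\]
\end{thm}

So the lifetime is exponential and independent of the break position, and neither law depends on $b$. The position law is not uniform. For large $d$, equation \eqref{eqn:lambdachain} gives $\lambda_i^2\approx4\bar a^2/(a+2\bar a)$ far from the ends and $\lambda_1^2\approx\bar a^2/(a+\bar a)$. The first bond thus carries between $1/2$ and $1/\sqrt2$ times the weight of an inner one. For the Brownian chain of \cite{ABL} this factor is $1/2$.

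\paragraph{Slow pulling.}
Note that $\frac{\dd}{\dd f}\Delta_f=-(\bar r_f-r_f)<0$.

\begin{thm}\label{thm:pulling}
Let $m\le m_0\min(1,\nu)$, and let $\beta^{-1}\ln(1/\eps)\to\Delta_{f_\infty}$ for some $f_\infty\in(f_0,f_1)$. Put $w:=\bar r_{f_\infty}-r_{f_\infty}$, and let $f_\ast$ solve $\Gamma(f_\ast)=\eps\beta w$. Then, as $\beta\to\infty$,
\[
 \P\big(\beta w\,(f_\ast-f(\tau))\le x,\ \tau=\tau^i\big)\to p_i(f_\infty)\exp(-e^{-x}),\qquad x\in\R,\quad 1\le i\le d .
\]
\end{thm}

\paragraph{A general escape law.}
Let $\Pi$ be an orthogonal projection in $\R^d$, and let $V_f(q)$ be smooth in $(f,q)\in[f_0,f_1]\times\R^d$. Consider
\begin{equation}\label{eqn:gle}
 \ddot q(t)=-\nabla V_{f(t)}(q(t))-\Pi\int_0^tk(t-s)\,\dot q(s)\,\dd s+\xi(t),
\end{equation}
where $\xi$ is a centered stationary Gaussian process with covariance $\beta^{-1}k(t-s)\Pi$. This is the exact equation of a system whose coordinates $\Pi q$ are coupled to oscillators in equilibrium \cite{Zwa}. Write
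\[
 \tilde k(\zeta):=\int_0^\infty e^{-\zeta t}k(t)\,\dd t,\qquad
 \hat k(\omega):=\int_\R e^{-i\omega t}k(t)\,\dd t,\qquad
 \kappa:=\sup_{\omega\in\R}|\tilde k(i\omega)| .
\]
We fix a compact set $\KK$, an open set $\OO$ whose closure lies in the interior of $\KK$, and disjoint open sets $\OO_1,\dots,\OO_J$. The assumptions are as follows; (V) and (O) are required for every $f$.

\begin{enumerate}
\item[(K)] The kernel $k$ is even, Lipschitz and positive definite, and $\int(1+|t|)^\alpha|k(t)|\,\dd t<\infty$ for some $\alpha\in(0,\frac12)$.

\item[(V)] There are a point $z_0$ with $V_f(z_0)=0$ and a level $\Delta_f>0$ such that the component $\CC$ of $z_0$ in $\{q\in\KK:V_f(q)\le\Delta_f\}$ contains exactly $J+1\ge2$ critical points $z_0,\dots,z_J$, which depend continuously on $f$. The Hessian $A$ at $z_0$ is positive definite. For $i\ge1$ we have $V_f(z_i)=\Delta_f$, and the Hessian $B_i$ is non-degenerate with exactly one negative eigenvalue. The set $\CC\setminus\{z_1,\dots,z_J\}$ has $J+1$ components, the {\it well} $\VV_0\ni z_0$ and the {\it valleys} $\VV_1,\dots,\VV_J$. Moreover $z_i\in\overline{\VV_0}\cap\overline{\VV_i}$, $\overline{\VV_0}\subset\OO$ and $\overline{\VV_i}\subset\OO_i$.

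\item[(O)] No eigenvector of $A$ lies in $\ker\Pi$. For every $v_0$ there is $C$, independent of $f$, with the following property. If $q$ is a path in $\KK$ on an interval $[t_0,t_1]$, with $|\dot q|\le v_0$ and $\ddot q=-\nabla V_f(q)+\Pi\Phi$, then
\[
 \|\dot q\|\le C\big(\|\Pi\dot q\|+\|\Phi\|+\BB\big),\qquad
 \BB:=\sum_{t\in\{t_0,t_1\}}\big(|\dot q(t)|+|\nabla V_f(q(t))|\big).
\]
Here and below $\|\cdot\|$ is the $L^2$-norm on the interval.
\end{enumerate}

Assumption (O) says that the bath feels every motion of the system. It is trivial when $\Pi$ is the identity. For the chain, where only one coordinate is coupled, it is proved in Lemma~\ref{lem:chainobs}.

Let $(q(0),\dot q(0))$ be independent of $\xi$, with density proportional to $\exp(-\beta(V_{f_0}(q)+|\dot q|^2/2))$ on $\VV_0\times\R^d$. Let $\tau$ be the exit time of $q$ from $\OO$. By Lemma~\ref{lem:linear} below, the equation
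\begin{equation}\label{eqn:GH}
 \det\big(\lambda^2+B_i+\lambda\tilde k(\lambda)\Pi\big)=0
\end{equation}
has exactly one positive root $\lambda_i$. The Grote--Hynes rates and the accumulated rate are
\begin{equation}\label{eqn:rate}
 \Gamma_i(f):=\frac{\lambda_i}{2\pi}\sqrt{\frac{\det A}{|\det B_i|}}\;e^{-\beta\Delta_f},\qquad
 \Gamma:=\sum_{i=1}^J\Gamma_i,\qquad \Lambda(t):=\int_0^t\Gamma(f(s))\,\dd s .
\end{equation}

\begin{thm}\label{thm:general}
Assume (V) and (O). There is a constant $C_0$, depending only on $(V_f)$, $\KK$ and $\Pi$, such that the following holds for every kernel that satisfies (K) and
\begin{equation}\label{eqn:band}
 \hat k(\omega)>0\qquad\text{for }0<|\omega|\le C_0(1+\kappa).
\end{equation}
Let $\eps=0$, or let $f_0<f_1$ and $\eps\le e^{-c\beta}$ for some $c>0$. Let $T=T_\beta$ be such that $f(T)\le f_1$ and $\Lambda(T)$ is bounded. Then, as $\beta\to\infty$, we have $\P(\tau>T)=e^{-\Lambda(T)}+o(1)$ and
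\[
 \P\big(\tau\le T,\ q(\tau)\in\OO_i\big)=\int_0^T\Gamma_i(f(t))\,e^{-\Lambda(t)}\,\dd t+o(1),\qquad 1\le i\le J .
\]
\end{thm}

Condition \eqref{eqn:band} is automatic if $\hat k(\omega)>0$ for all $\omega\ne0$. It also allows baths of bounded spectrum, and baths with $\hat k(0)=0$. Its role is to exclude undamped vibrations at frequencies that the bath cannot absorb. For the chain it becomes the condition that the handle is light.

\paragraph{Ideas of the proofs and possible generalizations.}
The basic estimate (Lemma~\ref{lem:diss}) bounds the total motion of the system by the energy it loses. It holds for motions of large amplitude. It shows that a trajectory leaving a saddle cannot come back to one, and that each large excursion inside the well is over in a time much shorter than $\beta$. During such an excursion the motion may be chaotic. But excursions are so rare that the separation they create between two solutions is undone before the next ones occur. Hence two solutions driven by almost the same noise stay together until they escape (Lemma~\ref{lem:shadow}). We can then replace $\xi$ by a noise with finite range of dependence, which makes the blocks independent. The escape probability of one block is computed by counting signed crossings of a dividing surface. This is the reactive flux method \cite{Cha}, combined with Pollak's unstable mode. Radiation damping as a cause of relaxation is familiar at zero temperature, see \cite{KSK}.

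We do not treat an infinite chain in which all bonds are anharmonic, nor a handle whose particles are as heavy as the others. The proof uses that the radiated energy travels through a linear medium, and that this medium absorbs all relevant frequencies. The constant $m_0$ depends on $d$.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and geometry}

Until Section~\ref{sec:general} the force is frozen and we omit the index $f$. The constants $c,C$ do not depend on $\beta$. By compactness, they and all $o(1)$ terms are uniform in $f$. Statements are meant for large $\beta$. We change $V$ outside $\KK$ so that $V(q)=|q|^2$ for large $|q|$. We write $H:=V(q)+|\dot q|^2/2$, and $\sigma$ for the exit time from the interior of $\KK$. Three time scales are used throughout:
\[
 \ell_0:=\ln^2\beta,\qquad \ell:=\beta^{1/4},\qquad R:=e^{\sqrt\beta}.
\]

Let $\CC_\delta$ be the component of $z_0$ in $\{q\in\KK:V\le\Delta+\delta\}$. It decreases to $\CC$ as $\delta\downarrow0$. Let $n_i$ be the unit eigenvector of $B_i$ that belongs to the negative eigenvalue and points into $\VV_i$. Let $\Sigma_i$ be the component of $z_i$ in $\CC_\delta\cap(z_i+n_i^\perp)$. By the Morse lemma we can fix $\delta\in(0,1)$ so small that:
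\begin{itemize}
\item $V\ge\Delta+c|q-z_i|^2$ on $\Sigma_i$, and $|\nabla V|\ge c\,\dist(q,\{z_0,\dots,z_J\})$ on $\CC_\delta$;
\item $\CC_\delta\setminus\bigcup_i\Sigma_i$ is a disjoint union of relatively open sets $\NN_j\supset\VV_j$, $0\le j\le J$, with $\overline{\NN_0}\subset\OO$ and $\overline{\NN_i}\subset\OO_i$;
\item a path in $\CC_\delta$ can enter or leave $\NN_i$, $i\ge1$, only through $\Sigma_i$.
\end{itemize}
A path is {\it tame} on an interval if $q\in\CC_\delta$ and $H\le\Delta+\delta$ there. Its speed is then bounded by a constant that depends only on $V$ and $\KK$. Tame paths satisfy
\begin{equation}\label{eqn:agmon}
 |q(t)-q(s)|^2\le C\int_s^t|\nabla V(q)|\,|\dot q| .
\end{equation}
Indeed, let $D:=|q(t)-q(s)|$. The function $|q(\cdot)-q(s)|$ takes all values in $[0,D]$. A set of these values of measure at least $D/2$ differs by at least $D/(4J+4)$ from each $|z_j-q(s)|$, and at the corresponding times $|\nabla V|\ge cD$.

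Next we fix a small radius $\rho$ and put $\NN:=\NN_0\cup\bigcup_{i\ge1}\{|q-z_i|\le\rho\}$. We require that $\{|q-z_0|\le2\rho\}\subset\VV_0$, and that the closed $\rho$-neighbourhoods of $\NN$, $\NN_i$ and $\OO$ lie in $\OO$, $\OO_i$ and the interior of $\KK$, respectively. Then we fix $\rho_1\ll\rho$. Finally we fix $h\in(0,\Delta)$ such that $q\in\NN$ and $H\le h$ imply $|q-z_0|+|\dot q|\le\rho_1$. Further smallness conditions on $\rho$ and $\rho_1/\rho$ appear in the proofs. The constants that multiply $\rho$ or $\rho_1$ there do not depend on them.

\subsection{Stationarity and the flux formula}

Equation \eqref{eqn:gle} defines $q(t)$ for all $t\in\R$, and the path $q$ determines $\xi$. Let $\Q$ be the measure on paths under which $(q(0),\dot q(0))$ has density $e^{-\beta H}/Z$ on $\R^{2d}$, independently of $\xi$. We normalize by $\Q(q(0)\in\VV_0)=1$, so that
\[
 Z\sim(2\pi/\beta)^d(\det A)^{-1/2},\qquad \P=\Q\big(\,\cdot\,\cap\{q(0)\in\VV_0\}\big).
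\]
Let $\Q_i$ be defined like $\Q$, with Lebesgue measure for $q(0)$ replaced by surface measure on $\Sigma_i$.

\begin{lem}\label{lem:stat}
The measure $\Q$ is invariant under time shifts and time reversal. For fixed $0<h_1<h_2$ and all $t\ge0$,
\begin{equation}\label{eqn:high}
 \Q\Big(\sup_{[0,t]}H\ge h_2\Big)\le(1+t)\,e^{-\beta h_1}.
\end{equation}
Almost every path meets $\Sigma_i$ transversally, and for measurable $F\ge0$,
\begin{equation}\label{eqn:flux}
 \int\sum_{t:\,q(t)\in\Sigma_i}F\big(t,q(t+\cdot)\big)\,\dd\Q=\int_\R\int|\dot q(0)\cdot n_i|\,F(t,q)\,\dd\Q_i\,\dd t .
\end{equation}
\end{lem}

\begin{proof}
The reversed path solves \eqref{eqn:gle} with the reversed noise, which gives invariance under reversal. If $k(t)=\sum_jc_j^2\cos\omega_jt$ is a finite sum, then \eqref{eqn:gle} arises by eliminating $Q_j,P_j\in\Pi\R^d$ from
\[
 \ddot q=-\nabla V+\sum_jc_jQ_j,\qquad \dot Q_j=\omega_jP_j-c_j\Pi\dot q,\qquad \dot P_j=-\omega_jQ_j .
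\]
This flow preserves volume and $H+\frac12\sum_j(|Q_j|^2+|P_j|^2)$, and $\Q$ comes from its Gibbs measure. So $\Q$ is shift invariant. For general $k$, the Lipschitz property gives
\begin{equation}\label{eqn:khattail}
 \int_{|\omega|>x}\hat k\le Cx\int_0^{2/x}(k(0)-k(t))\,\dd t\le C/x .
\end{equation}
Round the frequencies in $k(t)=\frac1{2\pi}\int\cos(\omega t)\hat k(\omega)\,\dd\omega$ towards zero, to finer and finer finite grids. The resulting kernels converge locally uniformly, and by \eqref{eqn:khattail} they satisfy $k(0)-k(t)\le C|t|$ uniformly. Hence the noises converge weakly in $C(\R)$, the solutions converge weakly in $C^2(\R)$, and shift invariance passes to the limit.

For \eqref{eqn:high}, take a smooth $\chi\ge0$ that vanishes below $(h_1+h_2)/2$ and equals $1$ above $h_2$. Since $\dot H(0)=\dot q(0)\cdot\xi(0)$, the left-hand side is at most
$\int\big(\chi(H(0))+t\,|\chi'(H(0))|\,|\dot q(0)|\,|\xi(0)|\big)\,\dd\Q$, and this gives the bound.

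Transversality is Bulinskaya's lemma, and \eqref{eqn:flux} is Rice's formula with weights, cf.\ \cite{AW}. Indeed, the co-area formula and shift invariance give \eqref{eqn:flux} for almost every parallel translate of the hyperplane. Let $F$ be bounded and continuous, and supported where $t$ and the $C^2$-norm of $q$ on $[-1,1]$ are bounded, $|\dot q(0)\cdot n_i|\ge c$, and $q(0)$ is away from the rim of $\Sigma_i$. Then both sides are continuous in the translate. Such $F$ determine the measures.
\end{proof}

By Laplace's method, the measure $|\dot q(0)\cdot n_i|\,\Q_i$ has total mass of order $e^{-\beta\Delta}$, that is, of order $\Gamma$. We denote its normalization by $\P_i$. Under $\P_i$ the noise has its usual law and is independent of $(q(0),\dot q(0))$.

\subsection{A dissipation estimate}

\begin{lem}\label{lem:diss}
There is $C_0$, depending only on $V,\KK,\Pi$, such that \eqref{eqn:band} implies the following. Let $q$ be tame on $I=[t_0,t_1]$ and solve
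\[
 \ddot q=-\nabla V(q)-\Pi\int_{t_0}^tk(t-s)\dot q(s)\,\dd s+\Pi\eta
\]
there. Then $H(t_1)\le H(t_0)+\int_I\dot q\cdot\Pi\eta$, and
\begin{equation}\label{eqn:diss}
 \|\dot q\|^2+\|\nabla V(q)\|^2\le C\Big(\big(H(t_0)-H(t_1)\big)_++\|\eta\|^2+\BB^2\Big),
\end{equation}
where $C$ does not depend on $I$.
\end{lem}

\begin{proof}
Let $P:=\dot q\,1_I$, regarded as a function on $\R$. The energy balance reads
\begin{equation}\label{eqn:balance}
 H(t_0)-H(t_1)+\int_I\dot q\cdot\Pi\eta=\frac12\iint k(t-s)\,\Pi P(t)\cdot\Pi P(s)
 =\frac1{4\pi}\int\hat k\,|\Pi\hat P|^2=:\DD\ge0 .
\end{equation}
This proves the first claim.

{\it Step 1: Reduction to $\Pi P$.}
Write the equation as $\ddot q=-\nabla V+\Pi\Phi$. By Plancherel's theorem, $\|\Phi\|\le\kappa\|\Pi P\|+\|\eta\|$. An integration by parts gives
\[
 \|\nabla V\|^2=\int_I\nabla V\cdot\Pi\Phi+\int_I\dot q\cdot\nabla^2V\,\dot q-\big[\nabla V\cdot\dot q\big]_{t_0}^{t_1},
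\]
and therefore
\begin{equation}\label{eqn:accel}
 \|\nabla V\|+\|\ddot q\|\le C\big(\|\dot q\|+\|\Phi\|+\BB\big).
\end{equation}
Put $Y:=\|\dot q\|+\|\nabla V\|+\|\ddot q\|$. Combining \eqref{eqn:accel} with (O), we get
\begin{equation}\label{eqn:Y}
 Y\le C_1\big((1+\kappa)\|\Pi P\|+\|\eta\|+\BB\big),
\end{equation}
where $C_1$ does not depend on $k$. We take any $C_0\ge4C_1$ with $C_0\ge1+\sup_f|A|^{1/2}$, and put $\Omega_0:=C_0(1+\kappa)$.

{\it Step 2: Splitting of frequencies.}
We have $|\omega\hat P|\le|\widehat{\ddot q1_I}|+\BB$. So the part of $P$ with $|\omega|>\Omega_0$ has norm at most $Y/\Omega_0+C\BB$.

Let $L$ be large, and extend $q$ by constants outside $I$. The moving average $P_L(t):=(q(t)-q(t-L))/L$ satisfies $\|P_L\|_{L^2(\R)}^2\le CY^2/L$ by \eqref{eqn:agmon}. Also $|\hat P|\le2|\hat P_L|$ for $|\omega|\le1/L$. So the part of $P$ with $|\omega|\le1/L$ has norm at most $CL^{-1/2}Y$. We fix $L$ so that this is at most $Y/\Omega_0$.

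On the remaining range $\hat k$ is bounded below, by \eqref{eqn:band} and continuity. So that part of $\Pi P$ has norm at most $C\sqrt\DD$.

Altogether $\|\Pi P\|\le2Y/\Omega_0+C(\sqrt\DD+\BB)$. Inserting this into \eqref{eqn:Y} gives $Y\le C(\sqrt\DD+\|\eta\|+\BB)$. Since $\DD\le(H(t_0)-H(t_1))_++Y\|\eta\|$ by \eqref{eqn:balance}, we obtain \eqref{eqn:diss}.
\end{proof}

From now on we assume \eqref{eqn:band}. We shall use the following consequence twice.

\begin{lem}\label{lem:rest}
Let $q$ be tame on an interval of length $\ell/2$, with $\|\dot q\|^2+\|\nabla V\|^2\le C\ell^{1-2\alpha}$ there. Then there are a subinterval of length $3\ell_0$ and an index $j$ such that $|q-z_j|=o(1)$ on the whole subinterval, and $|\dot q|=o(1)$ at some point of it.
\end{lem}

\begin{proof}
On some subinterval of length $3\ell_0$, the integral of $|\dot q|^2+|\nabla V|^2$ is $O(\ell_0\ell^{-2\alpha})=o(1)$. So the integrand is $o(1)$ at some point, and by \eqref{eqn:agmon} the oscillation of $q$ is $o(1)$.
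\end{proof}

\subsection{The linearized equations}

Let $z$ be one of the critical points, with Hessian $B$. Put
\[
 y:=q-z,\qquad N(y):=By-\nabla V(z+y),\qquad \MM(\zeta):=\zeta^2+B+\zeta\tilde k(\zeta)\Pi .
\]
Let $G$ be the matrix function with Laplace transform $\MM^{-1}$. Then \eqref{eqn:gle} is equivalent, for $t\ge0$, to
\begin{equation}\label{eqn:duhamel}
 y=y^{\rm in}+G*\big(\xi+N(y)\big),\qquad y^{\rm in}:=G\,\dot y(0)+\big(\dot G+(G*k)\Pi\big)y(0),
\end{equation}
where $*$ is convolution on $[0,\infty)$.

\begin{lem}\label{lem:linear}
(a) At $z_0$ we have $\int_0^\infty(1+t)^\alpha|G|<\infty$ and $|G|+|\dot G|+|G*k|\le C(1+t)^{-\alpha}$.

(b) At a saddle, $\det\MM$ has exactly one zero $\lambda$ with $\operatorname{Re}\lambda>0$, and it is real. The kernel of $\MM(\lambda)$ is spanned by a unit vector $v$ with $v\cdot n_i>0$. For some $\gamma>0$ we have $G(t)=\gamma e^{\lambda t}vv^\top+G^c(t)$, where $|G^c|+|\dot G^c|\le Ce^{\lambda t/8}$.
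\end{lem}

\begin{proof}
For $\operatorname{Re}\zeta>0$ we have $\zeta\tilde k(\zeta)=\frac1{2\pi}\int\frac{\zeta^2}{\zeta^2+\omega^2}\hat k(\omega)\,\dd\omega$. So the imaginary part of $x^*\MM(\zeta)x$, $x\ne0$, has the sign of $\operatorname{Im}\zeta^2$, and all zeros in the open right half-plane are real. On $(0,\infty)$ the symmetric matrix $\MM$ has a positive definite derivative, starts from $B$, and tends to infinity.

(a) There is thus no zero with $\operatorname{Re}\zeta>0$, and none at $0$. Suppose that $\MM(i\omega)x=0$ with $\omega\ne0$ and $x\ne0$. Then $\omega^2\le|A|+\kappa|\omega|$, so $\hat k(\omega)>0$ by \eqref{eqn:band}. The imaginary part of $x^*\MM(i\omega)x$ is $\omega\hat k(\omega)|\Pi x|^2/2$. Hence $\Pi x=0$ and $Ax=\omega^2x$, contradicting (O).

We now use the weighted Paley--Wiener theorem \cite[Chapter~4]{GLS}. It concerns a system $\dot x=Dx+K*x$ with $(1+t)^\alpha K\in L^1$ and $\det(\zeta-D-\tilde K(\zeta))\ne0$ for $\operatorname{Re}\zeta\ge0$. It states that the fundamental solution and its derivative are integrable with weight $(1+t)^\alpha$. Applied to $x=(y,\dot y)$, it shows that $G,\dot G,\ddot G$ are integrable with this weight. The pointwise bounds follow.

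(b) Exactly one eigenvalue of $\MM$ crosses zero on $(0,\infty)$, and it does so with positive derivative. So $\MM^{-1}$ has a simple pole with residue $\gamma vv^\top$, where $\gamma>0$. We have $v\cdot Bv<0$, so $v\cdot n_i\ne0$, and we choose the sign of $v$ accordingly. Finally $\MM^{-1}=\zeta^{-2}+O(|\zeta|^{-3})$ at infinity, so we may move the contour of the Laplace inversion to $\operatorname{Re}\zeta=\lambda/8$.
\end{proof}

\begin{lem}\label{lem:trap}
Let $q$ solve \eqref{eqn:gle}, with $q\in\KK$ and $|\xi|\le C$ on $[0,t_0]$ and $|\dot q(0)|\le C$. Suppose that $t_0\ge\ell_0$, that $|q-z_0|\le\rho_1$ on $[t_0-\ell_0,t_0]$, and that $|\xi|\le\rho_1$ on $[t_0-\ell_0,t_1]$. Then $|q-z_0|<\rho$ on $[t_0,t_1]$.
\end{lem}

\begin{proof}
Use \eqref{eqn:duhamel} at $z_0$. The term $y^{\rm in}$ and the times before $t_0-\ell_0$ contribute $O(\ell_0^{-\alpha})$. As long as $|y|\le\rho$, the later times contribute at most $C(\rho_1+\rho^2)$. The sum is less than $\rho$.
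\end{proof}

\subsection{Estimates for the noise}

By a unit interval we mean one with integer endpoints.

\begin{lem}\label{lem:noise}
(a) For every $C'$ there is $C_*$ such that, with probability at least $1-e^{-\beta}$, the following holds on $[0,e^{C'\beta}]$. On each unit interval, the $\frac14$-H\"older norm of $\xi$ is at most $C_*$. Moreover, $\int_I|\xi|^2\le C_*$ whenever $I$ is a union of at most $\ell+2$ unit intervals inside a window of length $2R$.

(b) We have $\sup_{[-\beta,\beta]}|\xi|\le\beta^{-1/2}\ln\beta$ with probability tending to one, and $\sup_{[-\beta,\beta]}|\xi|\le\rho_1$ with probability at least $1-e^{-c\beta}$.

(c) There is a process $\xi^R$, defined jointly with $\xi$, whose restrictions to intervals at mutual distance at least $2R$ are independent, and such that $|\xi-\xi^R|\le R^{-\alpha/8}$ on $[0,e^{C'\beta}]$ with probability at least $1-e^{-\beta}$.
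\end{lem}

\begin{proof}
The law of $\sqrt\beta\,\xi$ does not depend on $\beta$, and its increments have variance at most $C|t-s|$. So (b) and the H\"older bound follow from Gaussian concentration (see \cite{AW}) and a union bound. On $L^2(I)$ the covariance operator of $\xi$ has norm at most $\|\hat k\|_\infty/\beta$ and trace $O(\ell/\beta)$. Hence $\P(\|\xi\|_{L^2(I)}>1+x)\le e^{-c\beta x^2}$. The number of sets $I$ is at most $e^{C'\beta}(2R+1)^{\ell+2}\le e^{(C'+1)\beta}$. This proves (a).

For (c), write $\xi(t)=\beta^{-1/2}\Pi\int g(t-s)\,\dd\mathbf B_s$, where $\hat g=\hat k^{1/2}$ and $\mathbf B$ is a two-sided Brownian motion. By (K), $\hat k$ is $\alpha$-H\"older. Together with \eqref{eqn:khattail} this gives, for $0<\theta\le1$,
\[
 \int|1-e^{i\theta t}|^2g(t)^2\,\dd t\le\frac1{2\pi}\int|\hat k(\omega+\theta)-\hat k(\omega)|\,\dd\omega\le C\theta^{\alpha/2}.
\]
Averaging over $\theta\in[0,1/R]$ yields $\int_{|t|>R/2}g^2\le CR^{-\alpha/2}$. Define $\xi^R$ with $g$ multiplied by a Lipschitz cutoff that equals $1$ on $[-R/2,R/2]$ and vanishes outside $[-R,R]$. Then $\xi-\xi^R$ has variance $O(R^{-\alpha/2})$, and its increments have variance $O(|t-s|)$. By Dudley's bound and concentration, it exceeds $R^{-\alpha/8}$ on a given unit interval with probability at most $\exp(-cR^{\alpha/4})$.
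\end{proof}

\section{The motion near a saddle}\label{sec:saddle}

Fix a saddle $z=z_i$, and write $B,n$ for $B_i,n_i$. Define
\[
 u_\pm:=v\cdot\Big(\pm\dot y(0)-\lambda^{-1}By(0)+\int_0^\infty e^{-\lambda t}\xi(\pm t)\,\dd t\Big),
\]
\[
 M_\xi:=\sup_{t\in\R}e^{-\lambda|t|/8}|\xi(t)|,\qquad M:=|y(0)|+|\dot y(0)|+M_\xi .
\]
Time reversal exchanges $u_+$ and $u_-$. Since $(\lambda+\tilde k(\lambda)\Pi)v=-Bv/\lambda$, formula \eqref{eqn:duhamel} and Lemma~\ref{lem:linear}(b) give, for $t\ge0$,
\begin{equation}\label{eqn:unstable}
\begin{split}
 &\big|y(t)-\gamma e^{\lambda t}u(t)\,v\big|\le CMe^{\lambda t/4}+C\int_0^te^{\lambda(t-s)/8}|N(y(s))|\,\dd s,\\
 &u(t):=u_++\int_0^te^{-\lambda s}\,v\cdot N(y(s))\,\dd s .
\end{split}
\end{equation}
By linearity, this also holds for the difference of two solutions, with $y$, $\xi$ and $N(y)$ replaced by their differences. With $\Theta:=1+\tilde k(\lambda)|\Pi v|^2/\lambda$ we have
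\begin{equation}\label{eqn:Theta}
 v\cdot Bv=-\lambda^2\Theta,\qquad
 \beta\var\Big(\int_0^\infty e^{-\lambda t}\,v\cdot\xi(\pm t)\,\dd t\Big)=\Theta-1 .
\end{equation}

\subsection{Trajectories do not linger}

\begin{lem}\label{lem:linger}
We have $\Q\big(|q(t)-z|\le\rho\text{ for all }|t|\le\ell_0\big)=o(e^{-\beta\Delta})$.
\end{lem}

\begin{proof}
{\it Step 1: Two solutions that stay near the saddle.}
Suppose that two solutions both stay within $\rho$ of $z$ on $[0,\ell_0]$. In this step $y,u,M$ refer to their difference. The difference of the nonlinear terms is at most $C\rho|y|$. Put $X:=\sup_{[0,\ell_0]}e^{-\lambda t/2}|y(t)|$. By \eqref{eqn:unstable},
\[
 |u(\ell_0)|\le Ce^{-\lambda\ell_0}+CMe^{-3\lambda\ell_0/4}+C\rho Xe^{-\lambda\ell_0/2},\qquad
 |u(t)|\le|u(\ell_0)|+C\rho Xe^{-\lambda t/2}.
\]
Inserting these bounds into \eqref{eqn:unstable} gives $X\le C(e^{-\lambda\ell_0/2}+M+\rho X)$. We absorb the last term and take $t=0$ in the second bound:
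\begin{equation}\label{eqn:cone}
 |u_+|\le C\rho M+Ce^{-\lambda\ell_0/2}.
\end{equation}

{\it Step 2: The event is thin.}
Fix $\xi$, $y(0)$ and the part of $\dot y(0)$ orthogonal to $v$. For two solutions that differ only in $v\cdot\dot y(0)$, the difference has $|u_+|=M$. By \eqref{eqn:cone}, the values of $v\cdot\dot y(0)$ for which the event occurs form a set of diameter at most $Ce^{-\lambda\ell_0/2}$.

{\it Step 3: The Gibbs weight on the event.}
Apply \eqref{eqn:cone}, in both time directions, to our solution and the trivial solution $y=0$, $\xi=0$. On the event, $\bar u:=(u_++u_-)/2$ satisfies $|\bar u|\le C\rho M+o(\beta^{-1})$.

Write $y(0)=xv+y'$ with $Bv\cdot y'=0$. The form $B$ is positive definite on such $y'$, since it has index one and $v\cdot Bv<0$. By \eqref{eqn:Theta},
\[
 \bar u=\lambda\Theta x+\Xi,\qquad \Xi:=\tfrac12\int e^{-\lambda|t|}\,v\cdot\xi(t)\,\dd t,\qquad \beta\var\Xi\le\Theta-1 .
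\]
Fix $\theta>0$ with $(1+\theta)(\Theta-1)<\Theta$. As $\lambda^2\Theta x^2=(\bar u-\Xi)^2/\Theta$, we get
\[
 \tfrac12\,y(0)\cdot By(0)\ge\tfrac12\,y'\cdot By'+\tfrac\theta4\lambda^2\Theta x^2-\frac{1+\theta}{2\Theta}\,\Xi^2-C\bar u^2 .
\]
The error in the quadratic approximation of $V$ is at most $C\rho|y(0)|^2$. For small $\rho$ we conclude that, on the event,
\[
 H(0)-\Delta\ge\tfrac14|\dot y(0)|^2-\frac{1+\theta}{2\Theta}\,\Xi^2-C\rho^2M_\xi^2-\beta^{-1}.
\]
By the choice of $\theta$, H\"older's inequality and Fernique's theorem, the expectation of
$\exp\big(\beta\frac{1+\theta}{2\Theta}\Xi^2+C\beta\rho^2M_\xi^2\big)$ is bounded if $\rho$ is small. We integrate over the initial data using Step 2. The measure of the event is at most $C\beta^de^{-\lambda\ell_0/2}e^{-\beta\Delta}$.
\end{proof}

\subsection{Typical crossings}

A path with $q(0)\in\Sigma_i$ is {\it typical forwards} if one of the following holds.
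\begin{enumerate}
\item[$(+)$] $u_+>0$ and $\sigma\le\ell$. On $[0,\sigma]$ the path is tame and stays in $\NN_i\cup\{|q-z_i|\le\rho\}$.
\item[$(-)$] $u_+<0$. On $[0,\ell]$ the path is tame and stays in $\NN$. On $[\ell,\beta]$ we have $|q-z_0|\le\rho$.
\end{enumerate}
It is {\it typical} if both the path and its reversal are typical forwards.

\begin{lem}\label{lem:typical}
The $\P_i$-probability that the path is typical tends to one.
\end{lem}

\begin{proof}
Since $\P_i$ is invariant under reversal, we need only consider positive times. The variables $\sqrt\beta M$ are tight, and $\sqrt\beta u_+$ converges to a law without atoms, as the variance computed in \eqref{eqn:varu} below is positive. We may therefore assume, at the cost of a probability that is small when $K$ is large, that
\[
 M\le K\beta^{-1/2},\qquad |u_+|\ge K^{-1}\beta^{-1/2},\qquad \sup_{[0,\beta]}|\xi|\le\beta^{-1/2}\ln\beta .
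\]
Then $\int_0^\ell(|\xi|+|\xi|^2)=o(1)$. By the first claim of Lemma~\ref{lem:diss}, the path is tame on $[0,\sigma\wedge\ell]$, and $H\le\Delta+o(1)$ there.

{\it Step 1: The path leaves the saddle.}
We have $|N(y)|\le C|y|^2$. A continuity argument in \eqref{eqn:unstable} shows that $|y(t)|\le CMe^{\lambda t}$ as long as $Me^{\lambda t}\le c$. Define $t_1=O(\ln\beta)$ by $Me^{\lambda t_1}=\theta$, where $\theta$ is a small constant. Then
\[
 y(t_1)=\gamma\theta\,\frac{u_+}M\,v+O(\theta^2)+o(1).
\]
Choose $\theta$ small in terms of $K$ and $\rho$. Then $|y|\le\rho$ on $[0,t_1]$ and $|y(t_1)|\ge c$. Moreover $q(t_1)\in\NN_i$ if $u_+>0$, and $q(t_1)\in\NN_0$ if $u_+<0$.

{\it Step 2: It does not come back.}
Suppose that at some $t\in[t_1,\sigma\wedge\ell]$ we have $|q(t)-z_j|+|\dot q(t)|=o(1)$, with $j\ge1$. Apply \eqref{eqn:diss} on $[0,t]$, with $\eta=\xi$. All terms on the right are $o(1)$. By \eqref{eqn:agmon}, $|q(t_1)-q(0)|=o(1)$, which contradicts Step 1.

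Since $H\le\Delta+o(1)$, any visit to some $\Sigma_j$ would be of this kind. So the path stays in $\NN_i$ or in $\NN_0$, respectively, on $[t_1,\sigma\wedge\ell]$.

{\it Step 3: It exits or settles.}
Suppose that $\sigma>\ell$. By \eqref{eqn:diss} on $[0,\ell]$, Lemma~\ref{lem:rest} applies on $[\ell/2,\ell]$. By Step 2, the critical point it provides is $z_0$. This is impossible if $u_+>0$, so $(+)$ holds in that case. If $u_+<0$, then $\sigma>\ell$ because the path stays in $\NN$, and Lemma~\ref{lem:trap} gives $(-)$.
\end{proof}

\section{Loss of memory}\label{sec:memory}

\subsection{Good blocks}

We consider a block $[0,S]$ whose length satisfies
\begin{equation}\label{eqn:S}
 S\ge e^{c\beta},\qquad \Gamma S\to0 .
\end{equation}
Let $E_i$ be the event that the path makes a short passage to the $i$-th exit. Precisely: $\sigma\le S$ and $q(\sigma)\in\NN_i$; there is a last time $\sigma^-\in[0,\sigma]$ at which $|q-z_0|\le\rho$; we have $\sigma-\sigma^-\le2\ell$; and the path is tame on $[\sigma^-,\sigma]$.

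A solution with $q(0)\in\VV_0$ is {\it good} if it has the following properties.
\begin{enumerate}
\item[(G1)] $H\le\Delta+\delta$ on $[0,S]$, and $H\le h$ on $[0,R]\cup[S-3R,S]$.
\item[(G2)] The bounds of Lemma~\ref{lem:noise}(a) hold on $[0,S+1]$, and $|\xi|\le\rho_1$ on $[S-\beta,S]$.
\item[(G3)] There is no interval of length $3\ell_0$ in $[0,S]$ on which $q$ stays within $\rho$ of a saddle.
\item[(G4)] Whenever $q(t)\in\Sigma_i$ with $t\in[0,S]$, the shifted path $q(t+\cdot)$ is typical.
\end{enumerate}
The set of {\it excursion times} is $\XX:=\{t\in[0,\sigma\wedge S]:|q(t)-z_0|>\rho\}$.

\begin{lem}\label{lem:good}
(a) We have $\P(q\text{ is not good})\le e^{-c\beta}+o(\Gamma S)$.

(b) For a good solution one of two cases occurs. Either $q$ stays in $\NN$ on $[0,S]$, and within $\rho_1$ of $z_0$ on $[S-3R,S]$. Or some $E_i$ occurs, $\sigma\le S-2R$, and $q$ stays in $\NN\cup\NN_i$ on $[0,\sigma]$.

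(c) For a good solution, $\XX\cap[0,R]=\emptyset$, and in each window of length $R$ the set $\XX$ is covered by at most $C$ intervals of length $\ell+1$.
\end{lem}

\begin{proof}
(a) Recall that $\P\le\Q$. Use \eqref{eqn:high} for (G1), and Lemma~\ref{lem:noise} for (G2). For (G3), use Lemma~\ref{lem:linger} at integer times. For (G4), use \eqref{eqn:flux} and Lemma~\ref{lem:typical}.

(b) The path starts in $\NN_0$ and is tame up to $\sigma\wedge S$. By (G1), all crossings of the $\Sigma_i$ take place in $[R,S-3R]$. After a crossing of type $(-)$ the path stays in $\NN$ and returns to $\NN_0$. So if all crossings are of this type, we are in the first case. Otherwise consider the first crossing of type $(+)$. Its reversal is of type $(-)$, since the path was in the interior of $\KK$ during the preceding time $\ell$. This gives the second case.

(c) The first claim follows from (G1). Let $R\le t\le\sigma\wedge S$, and put $t_0:=t-\ell$. On $[t_0,t]$ the path solves the equation of Lemma~\ref{lem:diss}, with
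\[
 \eta(s)=\xi(s)-\Pi\int_0^{t_0}k(s-s')\,\dot q(s')\,\dd s'.
\]
The integral is at most $C(1+s-t_0)^{-\alpha}$ in norm. By (G2), $\|\eta\|^2\le C\ell^{1-2\alpha}$. So Lemma~\ref{lem:rest} applies, and by (G3) its critical point is $z_0$. If $|\xi|\le\rho_1$ on $[t-\ell,t]$, then Lemma~\ref{lem:trap} shows that $t\notin\XX$.

Thus each point of $\XX$ is at most $\ell$ later than a time at which $|\xi|>\rho_1$. By the H\"older bound, a unit interval containing such a time carries $\int|\xi|^2\ge c$. By (G2), a window of length $2R$ contains a bounded number of these intervals.
\end{proof}

\subsection{Synchronization}

\begin{lem}\label{lem:shadow}
Let $q$ be a good solution. Let $q'$ solve \eqref{eqn:gle} from an initial time $-t_0\le0$, with the memory integral starting at $-t_0$, and with a continuous forcing $\xi'$ in place of $\xi$. Suppose that $|\xi'-\xi|\le R^{-\alpha/8}$ on $[0,\sigma\wedge S]$, and that one of the following holds.
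\begin{enumerate}
\item[(i)] $t_0=0$, and $q'$ has the same initial data as $q$.
\item[(ii)] $t_0\ge\beta$ and $|\dot q'(-t_0)|\le C$. On $[-t_0,0]$ we have $q'\in\KK$ and $|\xi'|\le C$. On $[-\beta/2,0]$ we have $|q'-z_0|\le2\rho$ and $|\xi'|\le2\rho_1$.
\end{enumerate}
Then $|q'-q|<\rho$ on $[0,\sigma\wedge S]$.
\end{lem}

\begin{proof}
{\it Step 1: The equation for the difference.}
Put $D:=q'-q$. Write \eqref{eqn:duhamel} at $z_0$ for both solutions, each from its own initial time, and subtract. For $t\ge0$ this gives
\[
 D=D^0+G*\big(N(q'-z_0)-N(q-z_0)\big).
\]
Here $D^0$ collects the two terms $y^{\rm in}$, the term $G*(\xi'-\xi)$, and the integral over the past of $q'$. In case (ii) the initial data of $q$ are within $\rho_1$ of $(z_0,0)$, by (G1). By Lemma~\ref{lem:linear}(a), in both cases
\[
 |D^0|\le C(\rho_1+\rho^2)+o(1)\le\rho/4,\qquad |D^0(t)|\le C\big(t^{-\alpha}+R^{-\alpha/8}\big).
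\]

{\it Step 2: Outside the excursions.}
We work up to the first time $t_1$ at which $|D|=\rho$, or up to $t_1=\sigma\wedge S$ if there is none. Then the difference of the nonlinear terms is at most $(C_2\rho+C1_\XX)|D|$. Choose $\rho$ so that $g_0:=C_2\rho|G|$ has $\int(1+t)^\alpha g_0\le1/2$. Summing the Neumann series of $g_0$, we obtain
\begin{equation}\label{eqn:volterra}
 |D|\le D^1+g_1*(1_\XX|D|).
\end{equation}
Here $g_1\ge0$ is bounded, $\int(1+t)^\alpha g_1\le C$, $D^1\le\rho/2$, and $D^1(t)\le CR^{-\alpha/8}$ for $t\ge R$.

{\it Step 3: The excursions.}
Let $D^*$ be the supremum of $|D|$ over $\XX\cap[0,t_1]$, and let $t$ be a point of this set. By Lemma~\ref{lem:good}(c), the window $[t-R,t]$ contains an interval of length $cR$ that does not meet $\XX$. Let $t_2$ be its right endpoint. Then $\XX\cap[t_2,t]$ has measure at most $C\ell$. For $s\in\XX\cap[t_2,t]$, inequality \eqref{eqn:volterra} gives
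\[
 |D(s)|\le CR^{-\alpha/8}+CR^{-\alpha}D^*+C\int_{t_2}^s1_\XX|D| .
\]
By Gronwall's lemma, $|D(t)|\le Ce^{C\ell}(R^{-\alpha/8}+R^{-\alpha}D^*)$. Since $\ell=o(\ln R)$, taking the supremum over $t$ shows that $D^*=o(1)$. Now \eqref{eqn:volterra} gives $|D|\le\rho/2+o(1)$ on $[0,t_1]$. So $|D|$ never reaches $\rho$.
\end{proof}

Combining this with Lemma~\ref{lem:good}(b) and the choice of $\rho$, we get the following for any such $q'$:
\begin{equation}\label{eqn:transfer}
\begin{split}
 &\text{if no $E_i$ occurs, then $q'$ stays in $\OO$ on $[0,S]$;}\\
 &\text{if $E_i$ occurs, then $q'$ leaves $\OO$ by time $S-2R$, at a point of $\OO_i$.}
\end{split}
\end{equation}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The escape probability of one block}

\begin{prop}\label{prop:block}
Under \eqref{eqn:S}, we have $\P(E_i)=(1+o(1))\,\Gamma_iS$.
\end{prop}

\begin{proof}
{\it Step 1: Counting crossings.}
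On $E_i$, the crossings of $\Sigma_i$ during $[\sigma^-,\sigma]$, counted with the sign of $\dot q\cdot n$, add up to one. Write $p:=\dot q(0)\cdot n$. By \eqref{eqn:flux},
\[
 \P(E_i)=\int_0^S\int p\,F_t\,\dd\Q_i\,\dd t .
\]
Here $F_t$ is the indicator of the following event: the path $q(\cdot-t)$ starts in $\VV_0$ and belongs to $E_i$, and its passage $[\sigma^-,\sigma]$ contains $t$.

We claim that, uniformly in $t\in[\beta,S-\beta]$,
\begin{equation}\label{eqn:claim}
 \P_i\big(F_t\ne1_{\{u_+>0>u_-\}}\big)\to0 .
\end{equation}
By Lemma~\ref{lem:typical} we may assume that the path is typical. If $u_+<0$, it returns to within $\rho$ of $z_0$ before it exits, so $F_t=0$. If $u_->0$, it was outside the interior of $\KK$ at some time in $[-\ell,0]$, so again $F_t=0$. If $u_+>0>u_-$, then time $0$ lies in a short passage. In that case $F_t=1$ provided that the path stays in $\OO$ on $[-t,0]$ and $q(-t)\in\VV_0$.

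To check this, let $q'$ be the reversed path, with time counted from $\beta$. Compare it with a solution $q''$ that is driven by the same noise from then on, and has independent initial data from the Gibbs law in the well. The law of $q''$ is $\P$. By Lemma~\ref{lem:good}(a), \eqref{eqn:flux} and \eqref{eqn:S}, with probability tending to one $q''$ is good and does not meet any $\Sigma_j$ during $[0,S]$. By \eqref{eqn:high}, with probability tending to one it also has $H\le h$ at time $t-\beta$. By $(-)$ and Lemma~\ref{lem:noise}(b), $q'$ satisfies (ii) of Lemma~\ref{lem:shadow}. So $q'$ stays in $\OO$, and is within $2\rho$ of $z_0$ at time $t-\beta$. This proves \eqref{eqn:claim}.

The measure $|p|\Q_i$ has mass $O(\Gamma_i)$, and $\beta=o(S)$. Hence
\[
 \P(E_i)=S\int p\,1_{\{u_+>0>u_-\}}\,\dd\Q_i+o(\Gamma_iS).
\]
Time reversal changes the sign of $p$ and exchanges $u_\pm$. So $\int p\,1_{\{u_+>0,\,u_->0\}}\,\dd\Q_i=0$, and we may replace the indicator by $1_{\{u_+>0\}}$.

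{\it Step 2: A Gaussian computation.}
Let $Bn=-\mu n$. By Laplace's method, $\Q_i$ has mass
\[
 (1+o(1))\sqrt{\frac\beta{2\pi}}\,\sqrt{\frac{\mu\det A}{|\det B|}}\;e^{-\beta\Delta}.
\]
After normalization, $y(0)$ is asymptotically, in total variation, a centered Gaussian vector in $n^\perp$ with covariance $\beta^{-1}B^{-1}$. It is independent of the Gaussian variables $\dot y(0)$ and $\xi$. For this Gaussian law, \eqref{eqn:Theta} gives
\begin{equation}\label{eqn:varu}
 \beta\var u_+=1+\frac{v\cdot Bv+\mu(v\cdot n)^2}{\lambda^2}+(\Theta-1)=\frac{\mu(v\cdot n)^2}{\lambda^2}.
\end{equation}
Also $\E[p\,u_+]=v\cdot n/\beta$. Therefore
\[
 \E\big[p\,1_{\{u_+>0\}}\big]=\frac{\E[p\,u_+]}{\sqrt{2\pi\var u_+}}=\frac\lambda{\sqrt{2\pi\beta\mu}} .
\]
Multiplying by the mass of $\Q_i$ gives $(1+o(1))\Gamma_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}\label{sec:general}

{\it Step 1: Blocks.}
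Fix a small $c_0>0$, so that $f(e^{c_0\beta})\le f_1$ and $\Lambda(e^{c_0\beta})\to0$. It suffices to treat $T\ge e^{c_0\beta}$, because the case of smaller $T$ then follows by monotonicity. Since $\Lambda(T)$ is bounded, $T\le e^{C\beta}$.

Divide $[0,T]$ into $L:=\lceil R\rceil$ blocks of length $S:=T/L$. Let them start at the times $t_j:=jS$, and put $f^j:=f(t_j)$. On one block the force changes by $O(1/R)$. So the rates $\Gamma_i$ vary by a factor $1+o(1)$ on each block, and by a bounded factor on any $L/\beta$ consecutive blocks. It follows that
\[
 \max_j\Gamma(f^j)S\le C\beta\Lambda(T)/L\to0 ,
\]
and \eqref{eqn:S} holds for every block.

Let $q^j$ solve \eqref{eqn:gle} with the frozen force $f^j$ and the noise $\xi(t_j+\cdot)$. Its initial data are drawn from the Gibbs law in the well, independently for different $j$ and independently of $\xi$. For $j=0$ we use the initial data of $q$. Let $E_i^j$ be the event $E_i$ for $q^j$. By Lemma~\ref{lem:good}(a),
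\begin{equation}\label{eqn:allgood}
 \sum_j\P(q^j\text{ is not good})\le Le^{-c\beta}+o(\Lambda(T))\to0 .
\end{equation}

{\it Step 2: The true solution follows the frozen ones.}
Suppose that all $q^j$ are good. For each $j$, the true solution solves the equation with frozen force $f^j$ and forcing
\[
 \xi'=\xi+\nabla V_{f^j}(q)-\nabla V_{f(t)}(q).
\]
The correction is bounded, and it is $O(1/R)$ on the blocks $j-1$ and $j$. On block $0$, Lemma~\ref{lem:shadow}(i) applies.

Suppose that the lemma applies on the blocks before $j$, and that no event $E_i$ occurs on any of them. Then $q$ stays in $\OO$ up to time $t_j$. By Lemma~\ref{lem:good}(b), it is within $\rho+\rho_1+o(1)$ of $z_0(f^j)$ on $[t_j-\beta,t_j]$. By (G2), $|\xi'|\le2\rho_1$ there. So Lemma~\ref{lem:shadow}(ii) applies on block $j$.

By induction and \eqref{eqn:transfer}, $\tau\le T$ holds if and only if some $E_i^j$ occurs. If $j$ is the first such block, then $q(\tau)\in\OO_i$.

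{\it Step 3: Independence.}
Let $\tilde q^j$ be defined like $q^j$, with the same initial data, but with the noise $\xi^R$ of Lemma~\ref{lem:noise}(c). Let $\tilde E_i^j$ be the event that $\tilde q^j$ leaves $\OO$ by time $S-2R$, at a point of $\OO_i$. For different $j$ these events depend on $\xi^R$ on intervals at distance at least $2R$, so they are independent.

By Lemma~\ref{lem:shadow}(i) and \eqref{eqn:transfer}, $\tilde E_i^j$ and $E_i^j$ coincide if $q^j$ is good and $|\xi-\xi^R|\le R^{-\alpha/8}$. From \eqref{eqn:allgood} and Proposition~\ref{prop:block} we obtain
\[
 \sum_j\big|\pi_i^j-\Gamma_i(f^j)S\big|\to0,\qquad \pi_i^j:=\P(\tilde E_i^j).
\]
Put $\pi^j:=\sum_i\pi_i^j$. By Step 2,
\[
 \P(\tau>T)=\prod_j(1-\pi^j)+o(1),\qquad
 \P\big(\tau\le T,\ q(\tau)\in\OO_i\big)=\sum_j\pi_i^j\prod_{l<j}(1-\pi^l)+o(1).
\]
Since $\max_j\pi^j\to0$, the products equal $e^{-\Lambda(T)}+o(1)$ and $e^{-\Lambda(t_j)}+o(1)$, respectively. The sum is thus a Riemann sum for the integral in the theorem. \hspace*{\fill}$\square$

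\subsection{Proof of Theorems~\ref{thm:constant} and~\ref{thm:pulling}}

Let $q:=(X^1,\dots,X^d)$ and $V_f(q):=\sum_{i\le d}W_f(r_i)$, and let $\Pi$ be the projection on the last coordinate.

\paragraph{Elimination of the handle.}
Put $\Omega:=2\sqrt{\nu/m}$ and
\[
 \psi:=\big(\sqrt\nu\,(r_{d+1}-1),\ \sqrt m\,\dot X^{d+1},\ \sqrt\nu\,(r_{d+2}-1),\ \sqrt m\,\dot X^{d+2},\ \ldots\big).
\]
Initially the entries of $\psi$ are independent and normal, with variance $1/\beta$. By \eqref{eqn:newton},
\[
 \dot\psi=\mathcal S\psi-\sqrt\nu\,\dot X^de_1,\qquad (\mathcal S\psi)_j:=\tfrac\Omega2(\psi_{j+1}-\psi_{j-1}),\qquad\psi_0:=0 .
\]
The handle acts on particle $d$ with the force $\sqrt\nu\,\psi_1$. The group $e^{t\mathcal S}$ is orthogonal, and its entries decay superexponentially away from the diagonal, so it acts on almost every $\psi(0)$. Duhamel's formula gives \eqref{eqn:gle}, with
\[
 k(t)=\nu\,(e^{t\mathcal S})_{11},\qquad \xi(t)=\sqrt\nu\,\big(e^{t\mathcal S}\psi(0)\big)_1\,e_d .
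\]
The spectral measure of $i\mathcal S$ at $e_1$ is the semicircle law on $[-\Omega,\Omega]$. Hence, as in \cite{Rub},
\[
 \hat k(\omega)=2\sqrt{m\nu}\,\big(1-\omega^2/\Omega^2\big)_+^{1/2},\qquad
 \tilde k(\zeta)=\frac{2\nu}{\zeta+\sqrt{\zeta^2+\Omega^2}},\qquad \kappa=\sqrt{m\nu}.
\]
The kernel is Lipschitz and $O(|t|^{-3/2})$, so (K) holds. Condition \eqref{eqn:band} reads $2\sqrt{\nu/m}>C_0(1+\sqrt{m\nu})$. It holds if $m\le m_0\min(1,\nu)$ with $m_0$ small.

\paragraph{The geometry.}
Choose $r_0<r'<r''<r_f$ and $b'>b$ such that $W_f(r'')>\Delta_f$ and $W_f(b')>0$ for all $f\in[f_0,f_1]$. Let
\[
 \KK:=\{r'\le r_j\le b'\ \forall j\},\qquad \OO:=\{r''<r_j<b\ \forall j\},
\]
\[
 \OO_i:=\{r_i>r_j\ \forall j\ne i\}\cap\{r_j>r''\ \forall j\},
\]
and extend $V_f$ smoothly from $\KK$ to $\R^d$. On $\KK$ all terms $W_f(r_j)$ are non-negative. So a point with $V_f\le\Delta_f$ can have $r_i=\bar r_f$ only if all other bonds have length $r_f$. These $d$ points are the saddles. The well is the part of $\{V_f\le\Delta_f\}$ where all bonds are shorter than $\bar r_f$, and $\VV_i$ is the part where bond $i$ alone is longer. This gives (V).

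An exit from $\OO$ at a point of $\OO_i$ is a break of bond $i$. The initial law of Section~\ref{sec:model} differs from that of Theorem~\ref{thm:general} by $o(1)$ in total variation.

\begin{lem}\label{lem:chainobs}
The chain satisfies (O).
\end{lem}

\begin{proof}
The matrix $A$ is tridiagonal with non-zero off-diagonal entries. So an eigenvector cannot have last coordinate zero.

For the inequality, put $F_i:=W_f'(r_i)$ for $i\le d$, and let $F_{d+1}$ be the last coordinate of $\Phi$. Then $\ddot X^i=F_{i+1}-F_i$ and $|F_i|\le C|\nabla V_f|$ for $i\le d$.Replacing $\Phi$ by $\Pi\Phi$, put $Y_0:=\|\dot X^d\|+\|\Phi\|+\BB$ and $Y_1:=\|\dot q\|+\|\Phi\|+\BB$. The derivation of \eqref{eqn:accel} did not use (O), so $\|\ddot q\|\le CY_1$. Integrating by parts, we get
\begin{equation}\label{eqn:obs1}
 \|F_i\|^2=\int F_i\,(F_{i+1}-\ddot X^i)\le\|F_i\|\,\|F_{i+1}\|+CY_1\|\dot X^i\|+C\BB^2 .
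\end{equation}
Choose a smooth $\varphi$ that equals $r-r_f$ near $r_f$ and $r-\bar r_f$ near $\bar r_f$. On $[r',b']$ we then have $|\varphi|\le C|W_f'|$ and $|1-\varphi'|\le C|W_f'|^2$. Since $\dot r_i$ is bounded,
\begin{equation}\label{eqn:obs2}
 \|\dot r_i\|^2=\big[\varphi(r_i)\dot r_i\big]_{t_0}^{t_1}-\int\varphi(r_i)\,\ddot r_i+\int\big(1-\varphi'(r_i)\big)\dot r_i^2
 \le C\big(\BB^2+Y_1\|F_i\|+\|F_i\|^2\big).
\end{equation}

Suppose that $\|\dot X^i\|+\|F_{i+1}\|\le CY_0^\theta Y_1^{1-\theta}$ for some $\theta\in(0,1]$. This holds for $i=d$, with $\theta=1$. Recall that $\BB\le Y_0\le Y_1$. Then \eqref{eqn:obs1} gives the same bound for $\|F_i\|$ with exponent $\theta/2$, and \eqref{eqn:obs2} gives it for $\|\dot r_i\|$ with exponent $\theta/4$. As $\dot X^{i-1}=\dot X^i-\dot r_i$, the hypothesis passes to $i-1$ with exponent $\theta/4$. After $d$ steps we have $Y_1\le CY_0^\theta Y_1^{1-\theta}$ with $\theta=4^{-d}$. Hence $Y_1\le CY_0$.
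\end{proof}

\paragraph{The rates.}
The change of variables from positions to bond lengths has determinant one. So $\det A=a^d$ and $|\det B_i|=a^{d-1}\bar a$.

Consider a mode proportional to $e^{\lambda t}$ at the $i$-th saddle, with displacements $y_j$. Let $F=-\bar a(y_i-y_{i-1})$ be the tension in bond $i$. Eliminating the particles one by one from both ends gives $Z_i^+y_i=-F$ and $y_{i-1}=F/Z_{i-1}^-$. So \eqref{eqn:GH} is equivalent to \eqref{eqn:lambdachain}, and \eqref{eqn:rate} becomes \eqref{eqn:ratechain}.

Theorem~\ref{thm:constant} is now Theorem~\ref{thm:general} with $T=x/\Gamma(f_0)$.

For Theorem~\ref{thm:pulling}, note that $f_\ast\to f_\infty$. Define $T$ by $f(T)=f_\ast-x/(\beta w)$. By Laplace's method,
\[
 \Lambda(T)=\eps^{-1}\int_{f_0}^{f(T)}\Gamma(f)\,\dd f=(1+o(1))\,\frac{\Gamma(f(T))}{\eps\beta w}\to e^{-x},
\]
and all but $o(1)$ of this integral comes from forces $f_\infty+o(1)$. For these forces $\Gamma_i/\Gamma\to p_i(f_\infty)$. So Theorem~\ref{thm:general} gives
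\[
 \P(\tau\le T,\ \tau=\tau^i)\to p_i(f_\infty)\big(1-\exp(-e^{-x})\big).
\]
Letting $x\to-\infty$ shows that $\P(\tau=\tau^i)\to p_i(f_\infty)$, and the theorem follows by subtraction. \hspace*{\fill}$\square$

\end{document}
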